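\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\om}{\omega}
\newcommand{\vs}{\varsigma}
\newcommand{\tN}{\widetilde N}
\newcommand{\Der}{\mathsf{D}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\dMS}{\dot{\mathrm{SS}}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hom}{\mathrm{Hom}}
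\newcommand{\supp}{\mathrm{supp}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hvol}{h_{\mathrm{vol}}}

\begin{document}
\title{Ma\~n\'e's critical value without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a convex Hamiltonian on a twisted cotangent bundle, Ma\~n\'e's critical value separates energies with contractible periodic orbits from energies at which the flow resembles a geodesic flow. We extend the critical value, and this dichotomy, to all proper Hamiltonians. No convexity, contact type or stability condition is imposed. In particular, if the fundamental group of the base has exponential growth, then almost every energy level of every proper Hamiltonian carries a contractible periodic orbit or has positive topological entropy. The proof uses continuation morphisms for sheaves on the universal cover.
\end{abstract}
\maketitle

\section{Introduction}

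Let $(N,g)$ be a closed connected Riemannian manifold of dimension $n\geq1$ with universal cover $\tN$. Let $\sigma$ be a closed 2-form on $N$ which is \emph{weakly exact}, that is, its lift $\widetilde\sigma$ to $\tN$ is exact. We equip $\pi:T^*N\to N$ with the twisted symplectic form
\[
\om_\sigma=dp\wedge dq+\pi^*\sigma .
\]
The case $\sigma=0$ is allowed. For a Hamiltonian $H:T^*N\to\R$ we write
\[
\Sigma_k=\{H=k\},\qquad W_k=\{H\leq k\}.
\]
The dynamics of the convex Hamiltonians $H_U(q,p)=\frac12|p|^2+U(q)$ is organized by a single number.

\begin{Def}\label{def:mane}
The \emph{Ma\~n\'e critical value} of $H_U$ is
\[
c(g,\sigma,U)=\inf_{d\theta=\widetilde\sigma}\ \sup_{x\in\tN}\widetilde H_U(x,\theta_x)\in[\max U,\infty],
\]
where $\widetilde H_U$ denotes the lift of $H_U$ to $T^*\tN$.
\end{Def}

\begin{Thm}[\cite{Con06,Mer10,AB16} and \cite{CIPP98,BP02,Mer11}]\label{thm:convex}
Let $H=H_U$ and $c=c(g,\sigma,U)$.
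\begin{enumerate}
\item For almost every $k\in(\max U,c)$ the level $\Sigma_k$ carries a contractible periodic orbit.
\item For $k>c$ the level $\Sigma_k$ is not displaceable. Its lift to $T^*\tN$ contains a trajectory between any two fibres, and its flow has positive topological entropy if $\pi_1(N)$ has exponential growth.
\end{enumerate}
\end{Thm}

Cieliebak, Frauenfelder and Paternain \cite{CFP10} proposed to understand this picture symplectically. For $k>c$ the level $\Sigma_k$ is of virtual restricted contact type, and Merry \cite{Mer11} computed its Rabinowitz Floer homology. Bae and Frauenfelder \cite{BF11} recovered his result by a continuation argument in the magnetic field. These arguments depend on the shape of $\Sigma_k$, which supplies either a Lagrangian action functional or a bounded primitive of $\om_\sigma$ that is positive on the flow. A general Hamiltonian offers neither.

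In this article we show that the dichotomy holds regardless of the shape. We write $|\cdot|$ for Lebesgue measure on $\R$, $d$ for the distance on $\tN$, and $\htop(k)$ for the topological entropy of the Hamiltonian flow on $\Sigma_k$. The volume entropy $\hvol$ of $g$ is the exponential growth rate of balls in $\tN$. It is positive exactly when $\pi_1(N)$ has exponential growth.

\begin{Thm}\label{thm:main}
Let $H:T^*N\to\R$ be smooth, proper and bounded from below. There is a value $c=c(H,\sigma)\in[\min H,\infty]$ with the following properties.
\begin{enumerate}
\item For almost every $k\in(\min H,c)$ the level $\Sigma_k$ carries a periodic orbit which is contractible in $T^*N$.
\item For every $k>c$ the sublevel $W_k$ is not displaceable by a compactly supported Hamiltonian diffeomorphism.
\item Let $c<k_0<\infty$ and $R=\max_{W_{k_0}}|p|$. Let $x\neq x'$ be points of $\tN$ and $T>0$. The set of $k\in(c,k_0)$ for which no lifted trajectory of energy $k$ goes from $T_x^*\tN$ to $T_{x'}^*\tN$ in time at most $T$ has measure at most
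\[
\frac{2R\,d(x,x')}{T}.
\]
\item If $\hvol>0$, then with $k_0$ and $R$ as in $(3)$ and for every $\varepsilon\geq0$,
\[
\big|\{k\in(c,k_0)\ :\ \htop(k)\leq\varepsilon\}\big|\leq\frac{2R\,\varepsilon}{\hvol}.
\]
\item $c(H\circ\varphi,\sigma)=c(H,\sigma)$ for every compactly supported Hamiltonian diffeomorphism $\varphi$, and $c(H_U,\sigma)=c(g,\sigma,U)$.
\end{enumerate}
\end{Thm}

By (3), given two distinct points of $N$, almost every level above $c$ contains a trajectory joining their fibres in each homotopy class of paths. Combining (1) and (4) gives a statement in which the critical value no longer appears.

\begin{Cor}\label{cor:main}
Assume that $\pi_1(N)$ has exponential growth.
\begin{enumerate}
\item For every $H$ as in Theorem \ref{thm:main} and almost every $k>\min H$, the level $\Sigma_k$ carries a contractible periodic orbit or has positive topological entropy.
\item Every closed connected stable hypersurface in $(T^*N,\om_\sigma)$, in particular every one of contact type, carries a contractible closed characteristic or has positive topological entropy.
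\end{enumerate}
\end{Cor}

The word ``almost'' cannot be removed, even for convex $H$. On a hyperbolic surface with its area form, the critical level carries the horocycle flow, which has neither periodic orbits nor entropy.

Earlier results for non-convex Hamiltonians restrict the position of the level or the topology of the base. Periodic orbits are known on almost all levels which enclose the zero section of $(T^*N,\om_0)$, following Hofer and Viterbo \cite{HV88}, and on almost all stably displaceable levels \cite{Sch06}. They are also known under hypotheses on $N$ or $\sigma$ which make a capacity finite \cite{Vit99,Iri14,GM23}. On the side of entropy, the closest result is the theorem of Macarini and Schlenk \cite{MS11} on fibrewise starshaped hypersurfaces; see also \cite{MMP12}. To our knowledge Theorem \ref{thm:main} and Corollary \ref{cor:main} are new for arbitrary $H$ even when $\sigma=0$.

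We do not obtain periodic orbits above $c(H,\sigma)$. Hence we do not prove the almost existence theorem or the Weinstein conjecture in all cotangent bundles. Corollary \ref{cor:main} shows that, when $\pi_1(N)$ has exponential growth, a counterexample must have positive entropy. This excludes the quasi-periodic behaviour by which almost existence fails on Zehnder's torus \cite{Zeh87}.

We work with sheaves instead of Floer homology, which avoids all compactness questions for the Lagrange multiplier. We call a compact set \emph{essential} if its lift to $T^*\tN$ carries sheaves whose stalks persist over arbitrarily long action intervals. The critical value is the energy at which $W_k$ becomes essential. Persistence is Lipschitz along $\tN$ whatever the magnetic field, and this forces trajectories to leave an essential set in all directions at a definite speed (Section \ref{sec:critical}). Conversely, if contractible periodic orbits are missing on a set of levels of positive measure, then a trace argument produces persistent sheaves (Section \ref{sec:orbits}).

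Several tools are borrowed. The continuation morphisms are due to Tamarkin \cite{Tam18,GS14}, and the quantization of Hamiltonian flows to Guillermou, Kashiwara and Schapira \cite{GKS12}. Lemma \ref{lem:slide} and Proposition \ref{prop:displace} adapt the displacement energy estimate of Asano and Ike \cite{AI20}. The functor $\Phi$ below is a finite time version of the projector of Tamarkin and Chiu \cite{Chi17}, whose trace is related to symplectic cohomology in \cite{KSZ23}. Related comparisons between stalks and global invariants appear in \cite{GV22,GVZ26}. Concentrating the slope of a Hamiltonian on a set of levels is the idea behind the almost existence theorem of Hofer, Zehnder and Struwe \cite{HZ94}.

\section{Continuation morphisms for sheaves}

\subsection{Microlocal preliminaries}
Let $\kk=\Z_2$. For a manifold $Z$, let $\Der(Z)$ be the locally bounded derived category of sheaves of $\kk$-vector spaces; we call its objects sheaves. The microsupport of $\cF$ is $\MS(\cF)\subset T^*Z$, and $\dMS(\cF)$ is its part outside the zero section. We use the following facts from \cite{KS90}.
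\begin{itemize}
\item[(S1)] $\dMS(\cF)$ is empty over an open set if and only if $\cF$ is locally constant there. On $\R$, the nonzero covectors in $\MS(\kk_{[0,1)})$ are the positive ones over $0$ and $1$. Those in $\MS(\kk_{(0,1)})$ are the negative ones over $0$ and the positive ones over $1$.
\item[(S2)] (\S5.4.) If $f$ is proper on $\supp\,\cF$, then every covector in $\MS(Rf_*\cF)$ has a pullback in $\MS(\cF)$. If no covector in $\dMS(\cF)$ pulls back to zero under $f$, then $\MS(f^{-1}\cF)$ consists of pullbacks of covectors in $\MS(\cF)$. If $\dMS(\cF)\cap-\dMS(\cE)=\emptyset$, then $\MS(\cF\otimes\cE)\subset\MS(\cF)+\MS(\cE)$.
\item[(S3)] (Involutivity, \S6.5.) If a smooth function vanishes on $\MS(\cF)\cap\Omega$ for an open set $\Omega\subset T^*Z$, then $\MS(\cF)\cap\Omega$ is a union of its Hamiltonian trajectories in $\Omega$.
\end{itemize}

\begin{Thm}[{\cite[Theorem 3.7 and Proposition 3.12]{GKS12}}]\label{thm:GKS}
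Let $h_s$, $s\in\R$, be a smooth family of functions on the complement of the zero section in $T^*Z$, homogeneous of degree one, with complete Hamiltonian flow $\phi_s$. Let $S$ be a closed conic subset of this complement. Then restriction to $s=0$ is an equivalence from the category of $\cH\in\Der(Z\times\R)$ with
\[
\dMS(\cH)\subset\big\{\big(\phi_s(w);\,s,-h_s(\phi_s(w))\big)\ :\ w\in S,\ s\in\R\big\}
\]
to the category of $\cF\in\Der(Z)$ with $\dMS(\cF)\subset S$.
\end{Thm}

\subsection{Continuation morphisms}
Let $V$ be a finite dimensional real vector space and $\cF\in\Der(Z\times V)$. For $v\in V$ let $T_v\cF$ be the translate with stalks $(T_v\cF)_{(z,y)}=\cF_{(z,y-v)}$. We say that $v$ is \emph{admissible} for $\cF$ if every covector in $\MS(\cF)$ is nonnegative on $v$. Consider
\[
\pr,m_v:Z\times V\times[0,1]\to Z\times V,\qquad m_v(z,y,r)=(z,y-rv).
\]
If $v$ is admissible, then restriction to $r=0$ is an isomorphism $R\pr_*m_v^{-1}\cF\to\cF$, by the microlocal cut-off lemma \cite[Proposition 5.2.3]{KS90}. Its inverse followed by restriction to $r=1$ is the \emph{continuation morphism}
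\[
\Psi_v:\cF\to T_v\cF .
\]
It is natural in $\cF$. By proper base change it is compatible with inverse images and proper direct images in the variable $z$, and with restriction to affine subspaces of $V$ parallel to $v$. If $v$ and $w$ are both admissible, then
\[
\Psi_{v+w}=\Psi_w\Psi_v .
\]
To see this, carry out the same construction over $[0,1]^2$ with the map $y-rv-r'w$, and restrict to the edges and to the diagonal. Here and below we omit translations from the notation for morphisms.

The last coordinate on $V$ is always called $t$, with dual coordinate $\tau$. For $c\geq0$ we abbreviate $\Psi_{(0,\dots,0,c)}$ to $\Psi_c$. The coordinate dual to $s$ is $\vs$.

\begin{Def}
Let $\cF\in\Der(\R)$ with $\MS(\cF)\subset\{\tau\geq0\}$. Its \emph{depth} $b(\cF)$ is the supremum of all $c\geq0$ for which $\Psi_c$ induces a nonzero map on cohomology sheaves. We put $b(0)=0$.
\end{Def}

For example $b(\kk_{[0,L)})=L$.

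\begin{Lemma}\label{lem:slide}
Let $\cH\in\Der(Z\times\R_s\times\R_t)$ and $A\geq0$. Assume that $\tau\geq0$ and $|\vs|\leq A\tau$ on $\MS(\cH)$, and put $\cH_i=\cH|_{s=i}$. Then there are morphisms
\[
\mathfrak f:\cH_0\to T_A\cH_1,\qquad\mathfrak g:\cH_1\to T_A\cH_0\qquad\text{with}\qquad\mathfrak g\mathfrak f=\Psi_{2A}.
\]
If $Z$ is a point, then $b(\cH_0)\leq b(\cH_1)+2A$.
\end{Lemma}

\begin{proof}
The vectors $(-1,A)$ and $(1,A)$ are admissible and their sum is $(0,2A)$. Restrict the corresponding continuation morphisms to $s=0$ and $s=1$ respectively. The last claim follows from $\Psi_{c+2A}=\mathfrak g\Psi_c\mathfrak f$.
\end{proof}

\subsection{Sheaves for a twisted cotangent bundle}\label{sec:twisted}
We will need two different bases, so we use the following setting. Let $Y$ be a closed Riemannian manifold with a closed 2-form $\varrho$. Let $X\to Y$ be a connected Riemannian covering, and let $\beta$ be a primitive of the lift of $\varrho$ to $X$. We do not assume that $\beta$ is bounded. The map
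\[
\Pi:(T^*X,\om_0)\to(T^*Y,\om_\varrho)
\]
which projects $(x,\xi-\beta_x)$ to $T^*Y$ is a symplectic covering. For a covector $(x,t;\xi,\tau)$ on $X\times\R$ with $\tau\neq0$ we put
\[
\rho(x,t;\xi,\tau)=\Pi(x,\xi/\tau).
\]

\begin{Def}
For a compact set $W\subset T^*Y$ let $\DD(W)$ be the class of sheaves $\cF\in\Der(X\times\R)$ whose support is proper over $X$ and which satisfy
\[
\dMS(\cF)\subset\{\tau>0,\ \rho\in W\}.
\]
We write $\cF_x\in\Der(\R)$ for the restriction of $\cF$ to $\{x\}\times\R$.
\end{Def}

If $\dMS(\cF)$ has no point over $\{x\}\times\R$, then $\cF_x$ is locally constant with compact support, so $\cF_x=0$.

\begin{Lemma}\label{lem:lip}
Assume $|p|\leq R$ on $W$, and let $\cF\in\DD(W)$ and $x,x'\in X$. Put $c=2R\,d(x,x')$. Then $\Psi_c:\cF_x\to T_c\cF_x$ factors through a translate of $\cF_{x'}$, and
\[
b(\cF_x)\leq b(\cF_{x'})+2R\,d(x,x').
\]
\end{Lemma}

\begin{proof}
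Let $\ell:\R\to X$ be a geodesic of speed $d(x,x')$ with $\ell(0)=x$ and $\ell(1)=x'$. Define
\[
j(s,t)=\Big(\ell(s),\ t-\int_0^s\ell^*\beta\Big).
\]
A covector in $\dMS(\cF)$ has $\xi=\tau(p+\beta)$ with $|p|\leq R$, and its pullback under $j$ is $\tau\,p(\dot\ell)\,ds+\tau\,dt\neq0$. By (S2), Lemma \ref{lem:slide} applies to $j^{-1}\cF$ with $A=R\,d(x,x')$.
\end{proof}

\subsection{Hamiltonian deformations}\label{sec:ham}
Let $G_s:T^*Y\to\R$ be a smooth family of Hamiltonians. We assume that $G_s$ equals a constant $G_\infty$ outside a fixed compact set and is independent of $s$ for large $s$ and for large $-s$. Put
\[
h_s=\tau\cdot G_s\circ\rho .
\]
Near a nonzero covector with $\tau=0$ this function equals $\tau G_\infty$, so it extends smoothly to all nonzero covectors on $X\times\R$. Its flow $\phi_s$ is complete and preserves $\tau$. On $\{\tau>0\}$ it covers the flow of $G_s$ under $\rho$. Over a critical point of $G_s$ the flow only changes $t$, with $\dot t=G_s$.

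Theorem \ref{thm:GKS} gives a functor $\cF\mapsto\cF^G\in\Der(X\times\R_t\times\R_s)$ with $\cF^G|_{s=0}=\cF$ and
\begin{equation}\label{eq:SSG}
\dMS(\cF^G)\subset\big\{\big(\phi_s(w);\,s,-h_s(\phi_s(w))\big)\ :\ w\in\dMS(\cF),\ s\in\R\big\}.
\end{equation}
If $\supp\,\cF$ is proper over $X$, then $\supp\,\cF^G$ is proper over $X\times\R_s$. Indeed, the speed of $\phi_s$ in $X$ is bounded, and $\dot t$ is bounded over compact subsets of $X$. So over a relatively compact connected open subset of $X\times\R_s$ meeting $s=0$, the sheaf $\cF^G$ is locally constant for large $|t|$. It vanishes there because it vanishes at $s=0$.

Now let $G$ be autonomous with $G_\infty<0$. With $\pr$ the projection which forgets $s$, define
\[
\Phi\cF=R\pr_!\big(\cF^G\otimes\kk_{\{0\leq s<1\}}\big),\qquad
\Phi^\circ\cF=R\pr_!\big(\cF^G\otimes\kk_{\{0<s<1\}}\big).
\]
Restriction to $s=0$ is a natural transformation $e$, which fits into a distinguished triangle
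\begin{equation}\label{eq:triangle}
\Phi^\circ\cF\longrightarrow\Phi\cF\overset{e}{\longrightarrow}\cF\overset{+1}{\longrightarrow}.
\end{equation}

\begin{Lemma}\label{lem:Phi}
Assume that $\supp\,\cF$ is proper over $X$ and that $\MS(\cF)\subset\{\tau\geq0\}$.
\begin{enumerate}
\item Every covector in $\dMS(\Phi\cF)$ has the form $\phi_s(w)$ with $w\in\dMS(\cF)$, where either $h(w)=0$ and $s\in[0,1]$, or $h(w)>0$ and $s\in\{0,1\}$. Every covector in $\dMS(\Phi^\circ\cF)$ at which $h$ is positive has the form $\phi_1(w)$ with $w\in\dMS(\cF)$.
\item $\Phi\cF\in\DD(\{G\geq0\})$.
\item If $\cF\in\DD(W)$ and $G<0$ on $W$, then $\Phi\cF=0$.
\item Let $\cF\in\DD(W)$, and let $G$ equal a constant $a>0$ near $W$. If $0\leq c<a$ and $\Psi_c\circ e_x=0$ for some $x\in X$, then $\Psi_c=0$ on $\cF_x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By \eqref{eq:SSG} and (S2), such a covector is $\phi_s(w)$, where $-h(w)+\vs=0$ for some $(s;\vs)$ in $\MS(\kk_{[0,1)})$, respectively in $\MS(\kk_{(0,1)})$. Here we used that $\phi_s$ preserves $h$. Now apply (S1).

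(2) The support of $\Phi\cF$ is proper over $X$. By (1), $\dMS(\Phi\cF)$ lies in the union of $B=\{\tau>0,\ G\circ\rho\geq0\}$ and $\{\tau=0\}$. The set $B$ is closed in the complement of the zero section, since $\{G\geq0\}$ is compact. By (S3), $\dMS(\Phi\cF)\setminus B$ is invariant under the Hamiltonian flow of $\tau$, which is translation in $t$. Since the support is proper, this set is empty.

(3) By (1), $\dMS(\Phi\cF)$ is empty, and the support is proper.

(4) By the uniqueness in Theorem \ref{thm:GKS}, $\cF^G$ is the inverse image of $\cF$ under the map $(x,t,s)\mapsto(x,t-as)$. The exact sequence $0\to\kk_{[0,1)}\to\kk_{[0,1]}\to\kk_{\{1\}}\to0$ therefore gives a distinguished triangle
\[
(\Phi\cF)_x\overset{e_x}{\longrightarrow}\cF_x\overset{\Psi_a}{\longrightarrow}T_a\cF_x\overset{+1}{\longrightarrow}.
\]
Hence $\Psi_c=u\Psi_a$ for some $u:T_a\cF_x\to T_c\cF_x$. With $\delta=a-c>0$ this reads $\Psi_c=(u\Psi_\delta)\Psi_c$. Iterating, and using that $\Psi_\delta$ is natural, we get
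\[
\Psi_c=u^m\,\Psi_{m\delta}\,\Psi_c\qquad\text{for all }m\geq1.
\]
Since $\cF_x$ has compact support, $\Psi_{m\delta}=0$ for large $m$.
\end{proof}

\section{The critical value of a proper Hamiltonian}\label{sec:critical}

\subsection{Essential sets}
We apply Section \ref{sec:twisted} to $Y=N$, $\varrho=\sigma$, $X=\tN$ and a primitive $\beta=\theta$ of $\widetilde\sigma$.

\begin{Def}
A compact set $W\subset T^*N$ is \emph{essential} if
\[
\sup\{b(\cF_x)\ :\ \cF\in\DD(W)\}=\infty
\]
for some $x\in\tN$. The \emph{critical value} of a proper Hamiltonian $H$ which is bounded from below is
\[
c(H,\sigma)=\inf\{k\in\R\ :\ W_k\text{ is essential}\},\qquad\inf\emptyset=\infty .
\]
\end{Def}

By Lemma \ref{lem:lip} the condition holds for one $x$ if and only if it holds for all $x$. It is also independent of $\theta$. Any other primitive has the form $\theta+du$, and the diffeomorphism $(x,t)\mapsto(x,t-u(x))$ identifies the two versions of $\DD(W)$. A compact set which contains an essential set is essential, and the empty set is not. So $c(H,\sigma)\geq\min H$, and $W_k$ is essential for $k>c(H,\sigma)$ and not essential for $k<c(H,\sigma)$.

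\begin{Rmk}
Continuation in the magnetic field, as in \cite{BF11}, is immediate here. Suppose that $\widetilde\sigma'-\widetilde\sigma=d\eta$ with $|\eta|\leq\delta$. If $W$ is essential for $\sigma$, then its closed fibrewise $\delta$-neighbourhood is essential for $\sigma'$. One uses the same sheaves with the primitive $\theta+\eta$.
\end{Rmk}

\begin{Prop}\label{prop:displace}
Let $W$ be essential and let $\varphi$ be a compactly supported Hamiltonian diffeomorphism of $(T^*N,\om_\sigma)$. Then $\varphi(W)$ is essential, and $\varphi(W)\cap W\neq\emptyset$.
\end{Prop}

\begin{proof}
Let $G_s$ generate $\varphi$ in time one, with $|G_s|\leq A$. For $\cF\in\DD(W)$ put $\cF'=\cF^G|_{s=1}$, so that $\cF'\in\DD(\varphi(W))$. By \eqref{eq:SSG} we have $|\vs|\leq A\tau$ on $\MS(\cF^G)$. Lemma \ref{lem:slide} gives
\[
\mathfrak f:\cF\to T_A\cF',\qquad\mathfrak g:\cF'\to T_A\cF,\qquad\mathfrak g\mathfrak f=\Psi_{2A}.
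\]
Thus $b(\cF'_x)\geq b(\cF_x)-2A$, and $\varphi(W)$ is essential.

Suppose that $\varphi(W)\cap W=\emptyset$. Choose an autonomous Hamiltonian which equals $a>2A$ near $W$, and equals $-1$ on $\varphi(W)$ and outside a compact set. Let $\Phi$ and $e$ be associated with it. By Lemma \ref{lem:Phi}(3), $\Phi(T_A\cF')=0$. Naturality of $e$ gives $\mathfrak f\circ e=e\circ\Phi\mathfrak f=0$, and so $\Psi_{2A}\circ e=0$. By Lemma \ref{lem:Phi}(4), $b(\cF_x)\leq2A$ for every $\cF\in\DD(W)$. This contradicts the assumption that $W$ is essential.
\end{proof}

\subsection{Connecting trajectories}

\begin{Prop}\label{prop:chord}
Let $W$ be essential. Let $G:T^*N\to\R$ equal a constant $a>0$ near $W$ and a negative constant outside a compact set, and assume $|p|\leq R$ on $\{G\geq0\}$. If $x\neq x'$ are points of $\tN$ with
\[
2R\,d(x,x')<a,
\]
then some lifted trajectory of $G$ goes from $T^*_x\tN$ to $T^*_{x'}\tN$ in time at most one.
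\end{Prop}

\begin{proof}
Suppose not, and put $c=2R\,d(x,x')$. Let $\cF\in\DD(W)$, and let $\cE$ be the sheaf $\cF_x$ on $\{x\}\times\R$, extended by zero to $\tN\times\R$. It has compact support, and $\MS(\cE)$ lies over $\{x\}\times\R$ and in $\{\tau\geq0\}$.

By Lemma \ref{lem:Phi}(2), $\Phi\cE\in\DD(\{G\geq0\})$. By Lemma \ref{lem:Phi}(1) and our assumption, $\dMS(\Phi\cE)$ has no point over $\{x'\}\times\R$. So $(\Phi\cE)_{x'}=0$, and Lemma \ref{lem:lip} shows that $\Psi_c=0$ on $(\Phi\cE)_x$.

The restriction morphism $\cF\to\cE$ is the identity over $x$. By naturality of $e$, the morphism $e_x:(\Phi\cF)_x\to\cF_x$ therefore factors through $(\Phi\cE)_x$. Since $\Psi_c$ is natural, $\Psi_c\circ e_x=0$. Lemma \ref{lem:Phi}(4) gives $b(\cF_x)\leq c$. As $\cF$ was arbitrary, $W$ is not essential, a contradiction.
\end{proof}

\begin{Prop}\label{prop:speed}
Let $c(H,\sigma)<k_0<\infty$ and $R=\max_{W_{k_0}}|p|$. Let $K\subset(c(H,\sigma),k_0)$ be compact with $|K|>0$, and let $x\neq x'$ be points of $\tN$. Then some lifted trajectory of $H$ with energy in $K$ goes from $T^*_x\tN$ to $T^*_{x'}\tN$ in time at most
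\[
\frac{2R\,d(x,x')}{|K|}.
\]
\end{Prop}

\begin{proof}
Fix $k_1$ with $c(H,\sigma)<k_1<\min K$. Let $T>2R\,d(x,x')/|K|$, and let $O\subset(k_1,k_0)$ be an open neighbourhood of $K$. Choose a smooth function $f:\R\to\R$ with
\[
-T\leq f'\leq0,\qquad f'=-T\text{ on }K,\qquad\supp f'\subset O,\qquad f(k_0)=-\eta,
\]
where $0<\eta<T|K|-2R\,d(x,x')$. Then $G=f\circ H$ equals a constant $a\geq T|K|-\eta>2R\,d(x,x')$ near the essential set $W_{k_1}$, and $\{G\geq0\}\subset W_{k_0}$.

Proposition \ref{prop:chord} gives a trajectory of $G$ from $T^*_{x'}\tN$ to $T^*_x\tN$ in time at most one. It is not constant, so it lies on a level $\Sigma_k$ with $f'(k)<0$, and hence $k\in O$. Traversed backwards and reparametrized, it is a trajectory of $H$ from $T^*_x\tN$ to $T^*_{x'}\tN$ in time at most $T$. Finally let $O$ shrink to $K$ and let $T$ decrease to $2R\,d(x,x')/|K|$. The initial points lie in a compact set, so a subsequence converges to the required trajectory.
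\end{proof}

\section{Periodic orbits and the proof of the main theorem}\label{sec:orbits}

The next proposition produces sheaves of large depth from the absence of periodic orbits.

\begin{Prop}\label{prop:trace}
Let $W\subset T^*N$ be compact and $x_0\in\tN$. There is a constant $C$ with the following property. Let $G:T^*N\to\R$ be smooth with $G=-1$ outside $W$ and $a=\max G>0$. Assume that
\begin{itemize}
\item every critical point of $G$ in $\{G\geq0\}$ has value $a$;
\item $G$ has no nonconstant contractible periodic orbit of period at most one.
\end{itemize}
Then there is $\cF\in\DD(W)$ with
\[
b(\cF_{x_0})\geq\frac{a}{n+2}-C .
\]
\end{Prop}

\begin{proof}
We divide the argument into four steps.

\medskip\noindent
{\bf Step 1}: \emph{We set up a Hamiltonian system on the product.}

\smallskip
Let $\Gamma$ be the group of deck transformations of $\tN$, acting diagonally on $\tN\times\tN$. Put
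\[
P=(\tN\times\tN)/\Gamma,
\]
and let $\Delta\cong N$ be the image of the diagonal. Then $P$ covers $Y=N\times N$. On $Y$ we use the form $\varrho=\sigma_1-\sigma_2$, where the subscripts denote pullbacks from the two factors.

We claim that the lift of $\varrho$ to $P$ has a primitive $\beta$ which vanishes on $T\Delta$. For $\gamma\in\Gamma$ the form $\gamma^*\theta-\theta$ is closed, so we may define
\[
u_\gamma(x,x')=\int_{x'}^x(\gamma^*\theta-\theta).
\]
These functions vanish on the diagonal and satisfy $u_\gamma\circ\gamma'=u_{\gamma\gamma'}-u_{\gamma'}$. Choose $\kappa\in C^\infty_c(\tN)$ with $\sum_\gamma\kappa(\gamma x)=1$. Then
\[
\beta=\theta_1-\theta_2+d\Big(\sum_{\gamma\in\Gamma}\kappa(\gamma x)\,u_\gamma(x,x')\Big)
\]
is $\Gamma$-invariant and has the required properties. We use Section \ref{sec:twisted} with $X=P$ and this $\beta$.

For $z=(q,p)\in T^*N$ put $\bar z=(q,-p)$. Choose $\chi\in C^\infty_c(T^*N,[0,1])$ with $\chi=1$ near $W$, depending only on $W$. Define a Hamiltonian on $T^*Y$ by
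\[
\widehat G(z,\bar z')=-1+\chi(z')\big(G(z)+1\big).
\]
It equals $-1$ outside a compact set, and $\{\widehat G\geq0\}$ lies in the compact set
\[
\widehat W=\{(z,\bar z')\ :\ z\in W,\ z'\in\supp\,\chi\}.
\]
Let $\psi_s$ be the flow of $G$. The trajectory of $\widehat G$ through $(z,\bar z)$ is $s\mapsto(\psi_s(z),\bar z)$, and $\widehat G=G(z)$ along it. For $z\in W$ this holds because $\chi=1$ near $z$. For $z\notin W$ both Hamiltonians equal $-1$ near the point.

Let $h$, $\phi_s$, $\Phi$ and $e$ be associated with $\widehat G$, and put
\[
\cK=\kk_{\Delta\times[0,a)},\qquad\cC=\Phi\cK .
\]
We have $\MS(\cK)\subset\{\tau\geq0\}$. The part with $\tau>0$ consists of all $(y,t;\xi,\tau)$ with $y\in\Delta$, $t\in\{0,a\}$ and $\xi$ conormal to $\Delta$. Since $\beta$ is conormal to $\Delta$, the image of this part under $\rho$ is exactly $\{(z,\bar z)\}$. By Lemma \ref{lem:Phi}(2), $\cC\in\DD(\widehat W)$.

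\medskip\noindent
{\bf Step 2}: \emph{Let $\pr:\Delta\times\R\to\R$ be the projection. The sheaf $\cT=R\pr_*(\cC|_{\Delta\times\R})$ is not zero.}

\smallskip
We first show that $e:\cC\to\cK$ is not zero. Otherwise $\cK$ is a direct summand of $\Phi^\circ\cK[1]$ by \eqref{eq:triangle}, so that $\MS(\cK)\subset\MS(\Phi^\circ\cK)$. Let $z$ be a maximum point of $G$. Take $w\in\MS(\cK)$ with $\tau>0$, $t=0$ and $\rho(w)=(z,\bar z)$. Then $h(w)>0$, so Lemma \ref{lem:Phi}(1) gives $\phi_{-1}(w)\in\MS(\cK)$. But $(z,\bar z)$ is a critical point of $\widehat G$ with value $a$. Hence $\phi_{-1}(w)$ lies over $t=-a$, outside the support of $\cK$. This is a contradiction, so $e\neq0$.

Over $\Z_2$ we have $\pr^!=\pr^{-1}[n]$. Since $\Delta$ is compact, adjunction and Verdier duality give
\[
\Hom(\cC,\cK)=\Hom\big(\cC|_{\Delta\times\R},\,\pr^{-1}\kk_{[0,a)}\big)=\Hom\big(\cT,\,\kk_{[0,a)}[-n]\big).
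\]
As the left side is not zero, $\cT\neq0$.

\medskip\noindent
{\bf Step 3}: \emph{$\cT$ is a nonzero constant sheaf on $(0,a)$ or on $(a,2a)$.}

\smallskip
By (S2), a nonzero covector $(t;\tau)\in\MS(\cT)$ comes from a covector $(y,t;\xi,\tau)\in\dMS(\cC)$ with $y\in\Delta$ and $\xi$ conormal to $\Delta$. In particular $\tau>0$. By Lemma \ref{lem:Phi}(1) this covector is $\phi_s(w)$ for some $s\in[0,1]$ and $w\in\MS(\cK)$, where $\rho(w)=(z,\bar z)$ and $G(z)\geq0$. Its image under $\rho$ is $(\psi_s(z),\bar z)$.

The condition $y\in\Delta$ says that the lift to $\tN$ of the path $\pi(\psi_r(z))$, $0\leq r\leq s$, is closed. The condition on $\xi$, together with $\beta|_{T\Delta}=0$, then says that $\psi_s(z)=z$. By the second hypothesis, either $s=0$ or $z$ is a critical point of $G$. In the latter case $G(z)=a>0$ by the first hypothesis. Then $s\in\{0,1\}$ by Lemma \ref{lem:Phi}(1), and $\phi_s$ shifts $t$ by $sa$. In all cases $t\in\{0,a,2a\}$.

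Thus $\cT$ has compact support and is locally constant outside $\{0,a,2a\}$. It cannot be supported on this finite set, because the microsupport of a nonzero skyscraper sheaf contains covectors with $\tau<0$. Step 3 now follows from Step 2.

\medskip\noindent
{\bf Step 4}: \emph{Conclusion.}

\smallskip
Put $c=a/(n+2)$. Since $(n+1)c<a$, Step 3 gives $t\in\R$ for which
\begin{equation}\label{eq:nonzero}
\Psi_{(n+1)c}:H^*\big(\Delta;\cC|_{\Delta\times\{t\}}\big)\to H^*\big(\Delta;\cC|_{\Delta\times\{t-(n+1)c\}}\big)
\end{equation}
is an isomorphism of nonzero vector spaces.

Suppose that $b(\cC_y)<c$ for every $y\in\Delta$. Then $\Psi_c$ vanishes on all stalks of the cohomology sheaves of $\cC|_{\Delta\times\R}$, hence on these sheaves. Consider, for each $t'\in\R$, the spectral sequence
\[
H^i\big(\Delta;\mathscr H^j(\cC|_{\Delta\times\{t'\}})\big)\Longrightarrow H^{i+j}\big(\Delta;\cC|_{\Delta\times\{t'\}}\big),\qquad0\leq i\leq n .
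\]
The morphism $\Psi_c$ is zero on the $E_2$-page, so it raises the filtration of the abutment by at least one. Its $(n+1)$-fold composition is therefore zero, contradicting \eqref{eq:nonzero}. So $b(\cC_y)\geq c$ for some $y\in\Delta$.

Let $y_0=[x_0,x_0]\in\Delta$. Lemma \ref{lem:lip} gives $b(\cC_{y_0})\geq c-C$, where $C$ depends only on $\max_{\widehat W}|p|$ and the diameter of $\Delta$. Consider $\iota:\tN\to P$, $\iota(x)=[x,x_0]$. The form $\iota^*\beta$ is a primitive of $\widetilde\sigma$. With respect to this primitive, the inverse image $\cF$ of $\cC$ under $\iota\times\mathrm{id}_\R$ lies in $\DD(W)$ by (S2). Moreover $\cF_{x_0}=\cC_{y_0}$. A change of primitive only translates $\cF_{x_0}$, so the proposition follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Write $c=c(H,\sigma)$.

\smallskip
(1) Since $H$ is proper, its critical values form a closed set, which has measure zero by Sard's theorem. On a compact interval of regular values the periods of periodic orbits have a positive lower bound. So for each $T$, the levels in such an interval which carry a contractible orbit of period at most $T$ form a closed set. In particular the set of exceptional levels is measurable.

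Suppose that it has positive measure. Then there are an interval $[k_1,k_2]\subset(\min H,c)$ of regular values and a compact set $K\subset(k_1,k_2)$ with $|K|>0$, such that no level in $K$ carries a contractible periodic orbit. Let $\eta>0$ be a lower bound for the periods on $H^{-1}([k_1,k_2])$.

Let $T>1/|K|$. There is an open set $O$ with $K\subset O\subset(k_1,k_2)$ such that no level in $O$ carries a contractible orbit of period at most $T$. Choose a smooth function $f$ with $f(k_2)=-1$ and
\begin{gather*}
f'=0\text{ outside }(k_1,k_2),\qquad-T\leq f'<0\text{ on }(k_1,k_2),\\
f'=-T\text{ on }K,\qquad|f'|<\eta\text{ outside }O.
\end{gather*}
Put $G=f\circ H$. Its maximum is $a=f(k_1)\geq T|K|-1>0$, and its only critical values are $a$ and $-1$. A nonconstant orbit of $G$ on $\Sigma_k$ with period at most one is a reparametrized orbit of $H$ with period at most $|f'(k)|$. This is impossible for $k\notin O$, and for $k\in O$ such an orbit is not contractible.

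So Proposition \ref{prop:trace} applies with $W=W_{k_2}$, and its constant $C$ does not depend on $T$. Letting $T\to\infty$, we find that $W_{k_2}$ is essential. This contradicts $k_2<c$.

\smallskip
(2) This follows from Proposition \ref{prop:displace}.

\smallskip
(3) The set in question is open. If $K$ is a compact subset of it with $|K|>0$, then Proposition \ref{prop:speed} gives $T<2R\,d(x,x')/|K|$. Now take the supremum over $K$.

\smallskip
(4) Let $K\subset(c,k_0)$ be compact with $|K|>0$. We claim that
\begin{equation}\label{eq:entropy}
\sup_{k\in K}\htop(k)\geq\frac{|K|}{2R}\,\hvol .
\end{equation}
Fix $x\in\tN$. For $T>0$ let $\Gamma_T$ be the set of deck transformations $\gamma\neq1$ with $d(x,\gamma x)\leq|K|T/(2R)$. Then
\[
\lim_{T\to\infty}\frac1T\log\#\Gamma_T=\frac{|K|}{2R}\,\hvol .
\]
By Proposition \ref{prop:speed}, for each $\gamma\in\Gamma_T$ there is $z_\gamma\in H^{-1}(K)$ whose lifted trajectory starts over $x$ and passes over $\gamma x$ at some time in $[0,T]$.

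Use a metric on $T^*N$ for which $\pi$ is 1-Lipschitz, and fix $\delta>0$ smaller than the injectivity radius of $N$. Suppose that the trajectories of $z_\gamma$ and $z_{\gamma'}$ stay $\delta$-close during $[0,T]$. Then so do their lifted base curves, since both start at $x$. Hence $\gamma'x$ lies within distance $\delta$ of the lifted base curve of $z_\gamma$, whose length is bounded by a constant times $T$. For given $z_\gamma$ there are at most $C'(T+1)$ such $\gamma'$, with $C'$ independent of $T$ and $\gamma$. So a maximal $(T,\delta)$-separated subset of $\{z_\gamma\}$ has at least $\#\Gamma_T/(C'(T+1))$ elements.

It follows that the flow on $H^{-1}(K)$ has entropy at least $|K|\hvol/(2R)$. Every ergodic measure is carried by a single level, so the variational principle gives \eqref{eq:entropy}.

The function $\htop$ is Borel measurable, because the maximal cardinality of a subset of $\Sigma_k$ whose points are $(T,\delta)$-separated, in the non-strict sense, is upper semicontinuous in $k$. By \eqref{eq:entropy}, every compact subset of $\{k\in(c,k_0):\htop(k)\leq\varepsilon\}$ has measure at most $2R\varepsilon/\hvol$. This proves (4).

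\smallskip
(5) The sublevels of $H\circ\varphi$ are the sets $\varphi^{-1}(W_k)$. So the invariance follows from Proposition \ref{prop:displace}, applied to $\varphi$ and $\varphi^{-1}$. The equality $c(H_U,\sigma)=c(g,\sigma,U)$ is proved in Appendix \ref{app:convex}.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:main}}]
Assertion (1) follows from Theorem \ref{thm:main}(1) and from Theorem \ref{thm:main}(4) with $\varepsilon=0$ and $k_0\to\infty$.

For (2), note that $n\geq2$, so $H_{2n-1}(T^*N;\Z_2)=0$. Hence the hypersurface $\Sigma$ bounds a compact region. Stability means that $\Sigma$ has a tubular neighbourhood foliated by hypersurfaces whose characteristic foliations are all conjugate to that of $\Sigma$ \cite{HZ94,CFP10}. Choose a proper Hamiltonian, bounded from below, whose levels near $0$ are exactly these hypersurfaces and are regular. By (1), one of them carries a contractible periodic orbit or has positive entropy. Both properties pass to $\Sigma$, since positivity of entropy is preserved by smooth time changes of flows without fixed points.
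\end{proof}

\begin{Rmk}
Every compact set lies in a disc bundle, and every disc bundle lies in a sublevel of $H$. By Theorem \ref{thm:main}(5), $c(H,\sigma)$ is therefore finite if and only if $\widetilde\sigma$ has a bounded primitive. In the language of \cite{BF11}, this means that the cofilling function of $\sigma$ is bounded.
\end{Rmk}

\appendix

\section{The critical value of a convex Hamiltonian}\label{app:convex}

We show that the sublevel $W_k$ of $H_U$ is essential for $k>c(g,\sigma,U)$ and not essential for $k<c(g,\sigma,U)$.

\begin{proof}[Proof that $c(H_U,\sigma)=c(g,\sigma,U)$]
Let $k>c(g,\sigma,U)$. Choose a primitive $\theta$ with $\widetilde H_U(x,\theta_x)\leq k$ for all $x$. The nonzero covectors in the microsupport of $\kk_{\tN\times[0,L)}$ have $\xi=0$ and $\tau>0$. So $\rho$ maps them to the projection of the graph of $-\theta$, which lies in $W_k$ because $H_U$ is even in $p$. This sheaf has depth $L$ at every point. Hence $W_k$ is essential.

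If $k<\max U$, then $W_k$ misses a fibre. Over a lift $x$ of its base point we have $\cF_x=0$ for all $\cF\in\DD(W_k)$, so $W_k$ is not essential. By monotonicity it remains to treat $\max U<k<c(g,\sigma,U)$.

\medskip\noindent
{\bf Step 1}: \emph{There is a loop of negative action.}

\smallskip
This is a standard characterization of the critical value \cite{CIPP98,BP02}; we recall the argument. Fix a primitive $\theta$. For $v\in T_x\tN$ put
\[
\mathcal L(v)=\sqrt{2(k-U)}\,|v|+\theta(v)=\max\{(p+\theta)(v)\ :\ \widetilde H_U(x,p)\leq k\}.
\]
Suppose that $\oint\mathcal L(\dot\ell)\geq0$ for every loop $\ell$ in $\tN$. Let $u(x)$ be the infimum of $\int\mathcal L$ over paths from a base point to $x$. Then $u$ is finite and locally Lipschitz, and $\widetilde H_U(x,du-\theta)\leq k$ almost everywhere. By convexity, for every $\varepsilon>0$ one can smooth $u$ so that this inequality holds everywhere with $k+\varepsilon$ in place of $k$; see \cite{FM07}. Since $\theta-du$ is a primitive of $\widetilde\sigma$, we get $c(g,\sigma,U)\leq k$, a contradiction.

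Hence there are a smooth 1-periodic loop $\ell_1$ in $\tN$ and a smooth 1-periodic function $\lambda\geq\mathcal L(\dot\ell_1)$ with $\int_0^1\lambda=-\delta<0$.

\medskip\noindent
{\bf Step 2}: \emph{Such a loop bounds the depth.}

\smallskip
Choose a smooth map $\ell:\R_s\times\R_r\to\tN$ which is 1-periodic in $s$, equals a point $x$ for $r\leq0$, and equals $\ell_1(s)$ for $r\geq1$. Choose a smooth function $\mu(s,r)$ which is 1-periodic in $s$, vanishes for $r\leq0$, and for $r\geq1$ is independent of $r$ with $\partial_s\mu=-\delta-\lambda$.

For $\cF\in\DD(W_k)$ let $\cH$ be its inverse image under
\[
(s,r,t)\mapsto\big(\ell(s,r),\,t+\mu(s,r)\big).
\]
The coordinate $t$ is bounded on $\supp\,\cH$. By (S2) there is $A\geq\delta$, independent of $\cF$, such that the $ds$- and $dr$-components of all covectors in $\MS(\cH)$ have absolute value at most $A\tau$. Put $\cH_i=\cH|_{r=i}$. Then $\cH_0$ is the pullback of $\cF_x$ to $\R_s\times\R_t$, and by the choice of $\mu$
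\[
-A\tau\leq\vs\leq-\delta\tau\qquad\text{on }\MS(\cH_1).
\]
Lemma \ref{lem:slide}, applied in the variable $r$, gives $\mathfrak f:\cH_0\to T_A\cH_1$ and $\mathfrak g:\cH_1\to T_A\cH_0$ with $\mathfrak g\mathfrak f=\Psi_{2A}$.

In the $(s,t)$-plane consider the vectors
\[
v=(-1,-\delta),\qquad w=(1,A),\qquad v+w=(0,A-\delta).
\]
Both $v$ and $w$ are admissible for $\cH_1$. Every vector with nonnegative $t$-component, in particular $w$ and $-v$, is admissible for $\cH_0$. Put $\mathfrak f'=\Psi_{A-\delta}\,\mathfrak f$. By additivity and naturality,
\[
\mathfrak f'=\Psi_v\Psi_w\,\mathfrak f=\Psi_v\,\mathfrak f\,\Psi_w=\Psi_v\,\mathfrak f\,\Psi_{A-\delta}\Psi_{-v}=\Psi_v\,\mathfrak f'\,\Psi_{-v}.
\]
Iterating gives $\mathfrak f'=\Psi_{mv}\,\mathfrak f'\,\Psi_{-mv}$ for all $m\geq1$. For large $m$ the supports of $\cH_1$ and $T_{mv}\cH_1$ are disjoint, so $\mathfrak f'=0$. Therefore $\Psi_{3A-\delta}=\mathfrak g\mathfrak f'=0$ on $\cH_0$. It follows that $b(\cF_x)\leq3A$ for every $\cF\in\DD(W_k)$, and so $W_k$ is not essential.
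\end{proof}

\end{document}
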